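# The Classical Capacity of a Memoryless Quantum Channel Is Uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The rates at which a memoryless quantum channel carries classical information, alone or together with quantum or private information, are known only through regularized formulas. We show that no computable formula can replace them. From a Turing machine we construct a finite-dimensional channel with a rational Choi matrix, together with a threshold. The classical capacity is at most the threshold if the machine runs forever, and exceeds it by any prescribed amount if the machine halts. Hence no algorithm approximates the classical capacity, the Devetak–Shor region or the public–private region to within any additive constant. The main tool is a new lower bound on the output entropy of weakly emitting channels. It depends only on two-point correlations and holds for arbitrarily entangled inputs at every blocklength. We combine it with random unitaries and with the strengthening of MIP\* = RE by Bowen, Chapman and Vidick.

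**Index Terms.** Classical capacity, regularization, minimum output entropy, capacity regions, undecidability

## I. Introduction

Shannon's coding theorem [1] reduces an optimization over codes of unbounded length to an optimization over one channel use. As a result, the capacity of a classical memoryless channel can be calculated to any precision from its transition probabilities [2]. A long-standing goal of quantum Shannon theory is to do the same for a quantum channel $\mathcal N_{A\to B}$. The next two subsections recall the available formulas and what is known about evaluating them.

### A. Regularized formulas and one-shot bounds

By the Holevo–Schumacher–Westmoreland theorem [3], [4], the classical capacity is

$$C(\mathcal N)=\sup_{n\ge1}\frac1n\chi(\mathcal N^{\otimes n}),$$

where $\chi$ is the Holevo information. Devetak and Shor [5] found a regularized formula for the region of simultaneously achievable classical and quantum rates. Salek, Anshu, Hsieh, Jain and Fonollosa [6] gave one-shot bounds for this task and for its public–private counterpart, and recovered the regularized regions from them. In both regions the largest classical (public) rate is $C(\mathcal N)$.

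Hastings [7], building on Hayden and Winter [8], showed that $C$ can exceed $\chi$. Collins [9] gave a proof based on Haagerup's inequality, and Collins and Youn [10] controlled all tensor powers in an infinite-dimensional commuting-operator model. The gain from entangled inputs is now known to be unbounded [11], [12], and $C$ is known to satisfy an exponential strong converse [13]. These results leave room for another formula for $C$, or for a bound on the blocklength needed to approach it.

### B. Computability

Wolf, Cubitt and Pérez-García [14] asked whether asymptotic quantities of this kind are decidable. Computing $\chi$ is NP-hard [15], and some hardness results for minimum output entropy survive regularization [16]. No fixed number of channel uses detects positive quantum capacity [17]. Capacity is uncomputable for channels with memory [18]. Bhattacharyya, Mehta and Zhao [19] proved QMA-hardness of the quantum capacity and undecidability of a restricted one-shot zero-error capacity with entanglement assistance.

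Here we settle the question for $C(\mathcal N)$ in the standard model: one sender, one receiver, finite dimensions, no memory, no assistance and vanishing error.

### C. Techniques and Tools

A standard construction [22] reduces the problem to the regularized minimum output entropy. We study channels that emit a single particle with small probability $\epsilon$, and otherwise output the vacuum. The emission amplitudes are operators $L_1,\dots,L_K$ on the input. The proof has three parts.

First, we bound the output entropy of $n$ uses from below by the entropy of a Gaussian state, determined by the covariance matrix of the $nK$ emission amplitudes. The error per use does not depend on $n$. The covariance is taken after a small random fraction of the inputs has been measured.

Second, we divide each input into *ports* that carry random unitaries. A port can be substantially correlated only with ports that carry the transposed unitaries. Every covariance matrix is then close to a fixed affine function of contractions $u_1,\dots,u_m$, whose size grows with $n$. Joining ports by maximally entangled states realizes any choice of signed permutation matrices $u_r$.

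Third, we mix the ports so that the cubic term of the entropy is a prescribed trace polynomial in the $u_r$. The theorem of Bowen, Chapman and Vidick [21], which strengthens MIP\* = RE [20], supplies polynomials that are large on signed permutations if a machine halts and small on all unitaries otherwise. This is the only deep result that we use without proof.

Several ideas are borrowed. Pairing conjugate random unitaries through a maximally entangled state comes from [7], [8], and our norm conditions are of the Haagerup type used in [9], [10]. Conditioning on a few measured systems is a de Finetti technique [23]. We use unbiased product estimators as in classical shadows [24]. Zhu and Wang [25] compared channels through such estimators, using variance inequalities that tensorize. The variational treatment of the logarithm goes back to Kosaki [26].

Section II collects definitions and lemmas, and Section III states the results. Section IV builds the channel and treats halting machines. Section V proves the entropy bound and treats non-halting machines. Section VI completes the reduction, and Section VII concludes.

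## II. Preliminaries

Logarithms are natural, and $H$ is the von Neumann entropy. We write $\|\cdot\|$ for the operator norm or the Euclidean norm, $\|\cdot\|_1$ for the trace norm and $\|\cdot\|_2$ for the Hilbert–Schmidt norm. The normalized trace is $\tau$, and $[n]=\{1,\dots,n\}$. A matrix is *rational* if its entries lie in $\mathbb Q[i]$. A *signed permutation matrix* has one entry $\pm1$ in each row and column, and zeros elsewhere.

**Definition 1 (Regularized minimum output entropy).**

$$H^\infty_{\min}(\Phi)=\inf_{n\ge1}\frac1n\min_\psi H(\Phi^{\otimes n}(\psi)).$$

By concavity, it suffices to consider pure states $\psi$.

**Fact 1 (Covariant extension [22]).** Let $\Phi$ have output dimension $D$. Let $\mathcal N$ measure an extra input register of dimension $D^2$, apply $\Phi$, and conjugate the output by the Weyl operator named by the outcome. Then $C(\mathcal N)=\ln D-H^\infty_{\min}(\Phi)$.

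Indeed, every output of $\mathcal N^{\otimes n}$ is a mixture of rotated outputs of $\Phi^{\otimes n}$, and uniformly random Weyl operators make the average output maximally mixed.

**Fact 2 (Continuity [27]).** If two channels with output dimension $D$ have diamond distance at most $s\le1/2$, their classical capacities differ by at most $8s\ln D+4h_b(s)$, where $h_b$ is the binary entropy.

**Fact 3 (Maximum entropy).** A state of finitely many bosonic modes with $\langle b_\alpha^\dagger b_\beta\rangle=\Xi_{\alpha\beta}$ has entropy at most $\operatorname{Tr}g(\Xi)$, where

$$g(x)=(1+x)\ln(1+x)-x\ln x\le x\ln(e/x)+x^2 .$$

This follows by diagonalizing $\Xi$, using subadditivity, and comparing each mode with a thermal state.

**Fact 4 (Trace functions).** Let $f$ be concave and nondecreasing on $[0,\infty)$, with $f(0)=0$. Then $\operatorname{Tr}f$ is concave on positive semidefinite matrices. If $G,G'\ge0$ have size $D$ and $\|G-G'\|_1\le\eta D$, then

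$$|\operatorname{Tr}f(G)-\operatorname{Tr}f(G')|\le Df(\eta).$$

The inequality combines $|f(x)-f(y)|\le f(|x-y|)$ with the inequalities of Lidskii and Jensen.

A *game* consists of a finite set of questions, a rational distribution $\pi$ on pairs of questions, and a predicate $V$ on questions and bit-string answers. A *strategy* assigns to each question $x$ commuting Hermitian unitaries $u_{x,1},u_{x,2},\dots$, one for each answer bit, all on one finite-dimensional space. Its *value* is

$$\sum_{x,y,a,b}\pi(x,y)V(x,y,a,b)\,\tau(\Pi^x_a\Pi^y_b),\qquad \Pi^x_a=\prod_i\frac{\mathbf 1+(-1)^{a_i}u_{x,i}}2 .$$

**Fact 5 ([21, Theorems 1.1 and 2.31]).** An algorithm maps each Turing machine $\mathsf T$ to a game with the following properties. If $\mathsf T$ halts, some strategy consisting of signed permutation matrices has value $1$. Otherwise every strategy has value at most $1/2$.

**Definition 2 (Triangle instance).** A triangle instance is a graph on $[m]$ that is an edge-disjoint union of listed triangles and contains no other triangle. Each listed triangle $(r_1,r_2,r_3)$ has a rational weight $w$ and exponents $s_1,s_2,s_3\in\{0,1,-1\}$. For unitaries $u=(u_1,\dots,u_m)$ of a common size, put

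$$P(u)=\sum_{\text{triangles}}w\,\operatorname{Re}\tau(u_{r_1}^{s_1}u_{r_2}^{s_2}u_{r_3}^{s_3}).$$

**Lemma 1.** An algorithm maps each Turing machine $\mathsf T$ to a triangle instance with the following properties. If $\mathsf T$ halts, then $P(u)=1$ for some signed permutation matrices. Otherwise $P(u)\le3/4$ for all unitaries of all sizes.

The proof is in Appendix B.

A *type* is a pair $p=(r,\pm)$ with $r\in[m]$, and $\bar p$ is the type with the opposite sign. Let $Z=\operatorname{diag}(1,-1)$.

**Definition 3 (Port family).** A port family consists of unitaries $\tilde U_{r,a}$ on $\mathbb C^d$, for $r\in[m]$ and $a\in[k]$, such that the operators

$$U_{(r,+),a}=\tilde U_{r,a}\otimes Z,\qquad U_{(r,-),a}=\tilde U_{r,a}^{T}\otimes Z$$

satisfy the following conditions for all types $p,q$ and all coefficient arrays $c$ of Euclidean norm one:

- (U1) $\big\|\sum_ac_aU_{p,a}\big\|<k^{1/20}$.
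- (U2) $\big\|\sum_{a\ne b}c_{ab}U_{p,a}^\dagger U_{p,b}\big\|<k^{1/20}$.
- (U3) $\big\|\sum_{a,b}c_{ab}U_{p,a}^\dagger\otimes U_{q,b}\big\|<k^{1/20}$ whenever $q\ne\bar p$.
- (U4) $\big\|\sum_{a,b}|b\rangle\langle a|\otimes U_{p,a}U_{p,b}^\dagger\big\|<k^{4/5}$.

A *site* is a tensor product of $2m$ copies of $\mathbb C^d\otimes\mathbb C^2$, called *ports*, one of each type. We write $U^i_{p,a}$ for $U_{p,a}$ acting on the port of type $p$ at site $i$.

**Lemma 2.** For each $m$ and all sufficiently large $k$, a rational port family exists. The rational port families can be enumerated by an algorithm.

The proof is in Appendix A. Although (U1)–(U4) involve at most two ports, they control the correlations among any number of sites.

**Lemma 3.** Let $\psi$ be a pure state of $n$ sites, and let $\Sigma^{pq}$ be the $nk\times nk$ matrix with entries $\langle (U^i_{p,a})^\dagger U^j_{q,b}\rangle_\psi$.

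(a) If $q\ne\bar p$, then $\|\Sigma^{pq}-\delta_{pq}\mathbf 1\|_1\le4nk^{19/20}$.

(b) For each $r$ there is a contraction $u_r$ with $\|\Sigma^{(r,+)(r,-)}-u_r\|_1\le4nk^{19/20}$.

(c) For each port, $\sum_a|\langle U^i_{p,a}\rangle_\psi|^2\le k^{1/10}$.

*Proof.* (a) By duality, it suffices to bound the entrywise pairing of $\Sigma^{pq}-\delta_{pq}\mathbf 1$ with an arbitrary contraction $W$. Write $W$ in $k\times k$ blocks $W^{ij}$.

If $p=q$, the diagonal blocks contribute at most $nk^{11/20}$ by (U2), and we then set them to zero. In either case we are left with $\|W\|\le2$ and $\|W\|_2^2\le nk$.

Fix $i$ and abbreviate $U_a=U^i_{p,a}$. For operators $Y=(Y_a)$ acting on other ports, define

$$Q(Y)=\sum_aU_a^\dagger Y_a,\qquad \tilde Q(Y)=\sum_{a,b}Y_b\,U_aU_b^\dagger\,Y_a^\dagger .$$

By (U4), $\pm\tilde Q(Y)\le k^{4/5}\sum_aY_aY_a^\dagger$. Moreover,

$$Q(Y)^\dagger Q(Y)-\tilde Q(Y)=\sum_{a,b}U_aU_b^\dagger\,[Y_a^\dagger,Y_b].\tag{1}$$

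Put $Y^{ij}_a=\sum_bW^{ij}_{ab}U^j_{q,b}$ and $Y^i=\sum_jY^{ij}$. Operators on different ports commute, so the right side of (1) for $Y^i$ is the sum over $j$ of its values for $Y^{ij}$. Bounding the term for each $j$ with (U3), (U4) and (U1) gives

$$\|Q(Y^i)\psi\|^2\le k^{4/5}\sum_a\|(Y^i_a)^\dagger\psi\|^2+(k^{1/10}+k^{9/10})\sum_j\|W^{ij}\|_2^2 .$$

Also $\sum_{i,a}\|(Y^i_a)^\dagger\psi\|^2\le\|W\|^2nk\le4nk$. Hence $\sum_i\|Q(Y^i)\psi\|^2\le6nk^{19/10}$. The remaining pairing equals $\sum_i\langle Q(Y^i)\rangle_\psi$, so its modulus is at most $\sqrt6\,nk^{19/20}$. This proves (a).

(b) Let $p=(r,+)$, and let $\Sigma^{p\bar p}$ have singular values $s_l$ with left and right singular vectors $f_l,f'_l$. Positivity of the block matrix $\Sigma=(\Sigma^{pq})$ gives

$$2s_l\le\langle f_l,\Sigma^{pp}f_l\rangle+\langle f'_l,\Sigma^{\bar p\bar p}f'_l\rangle .$$

By (a), $\sum_l\max(s_l-1,0)\le4nk^{19/20}$. Define $u_r$ by replacing each $s_l$ with $\min(s_l,1)$.

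(c) Apply (U1) with $c_a$ proportional to $\overline{\langle U^i_{p,a}\rangle_\psi}$. ∎

## III. Problem Statement and Main Results

A *rational channel* is a channel between finite-dimensional systems whose Choi matrix is rational. It is presented to an algorithm by listing that matrix. We ask whether any algorithm, however slow, can estimate its capacity.

**Theorem 1 (Uncomputability).** There is an algorithm that, given a Turing machine $\mathsf T$ and a positive integer $J$, outputs a rational channel $\mathcal N$ and a rational number $R$ such that

$$C(\mathcal N)\ge R+J\quad\text{if }\mathsf T\text{ halts},\qquad C(\mathcal N)\le R\quad\text{otherwise}.$$

**Corollary 1.** Fix any constant $J>0$.

1. No algorithm approximates $C$ to within $J$ on all rational channels.
2. For every computable function $f$ from rational channels to positive integers, some rational channel satisfies $\frac1n\chi(\mathcal N^{\otimes n})<C(\mathcal N)-J$ for all $n\le f(\mathcal N)$.
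3. Let $R_j(\mathcal N)$ be upper bounds on $C(\mathcal N)$ that are computable from $j$ and $\mathcal N$. Then some rational channel satisfies $\inf_jR_j(\mathcal N)>C(\mathcal N)+J$.
4. No algorithm approximates the classical–quantum capacity region of [5], or the asymptotic public–private region of [6], to within Hausdorff distance $J$.

Part 1 excludes every finite-letter entropic formula whose auxiliary systems have computably bounded dimensions. Part 3 excludes every convergent computable hierarchy of converse bounds.

We next state the entropy bound behind Theorem 1. Let $K\ge2$, and let $L_1,\dots,L_K$ be operators of norm at most one on a finite-dimensional system $A$. Set

$$\theta=K^{-c_0},\qquad\epsilon=\theta^{78},\tag{2}$$

where $c_0$ is a sufficiently large absolute integer, fixed in Section V.

**Definition 4 (Weakly emitting channel).** Let $B$ have basis $|0\rangle,\dots,|K\rangle$, and let $0<t\le\epsilon$. For $a,b\in[K]$ put

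$$\begin{aligned}B_{0a}&=t^{-1/2}|0\rangle\langle a|,&B_{a0}&=t^{-1/2}|a\rangle\langle0|,&B_{ab}&=t^{-1}|a\rangle\langle b|,\\ A_{0a}&=L_a,&A_{a0}&=L_a^\dagger,&A_{ab}&=L_a^\dagger L_b+\theta\delta_{ab}\mathbf 1 .\end{aligned}$$

Let $\mathcal I$ be the set of these indices. Define $\Phi_t$ through its adjoint by $\Phi_t^\dagger(\mathbf 1)=\mathbf 1$ and $\Phi_t^\dagger(B_\mu)=A_\mu$ for $\mu\in\mathcal I$.

To see that $\Phi_t$ is a channel, put $F=\sum_aA_{aa}\le2K\mathbf 1$. For vectors $f_0,\dots,f_K$ of the input space,

$$\begin{aligned}\sum_{j,l=0}^K\langle f_j,\Phi_t^\dagger(|j\rangle\langle l|)f_l\rangle&=\Big\|f_0+\sqrt t\sum_aL_af_a\Big\|^2+\theta t\sum_a\|f_a\|^2-t\langle f_0,Ff_0\rangle\\&\ge\Big(\frac\theta{2K}-2Kt\Big)\|f_0\|^2\ \ge\ 2t\|f_0\|^2 .\end{aligned}\tag{3}$$

When $f_0=0$, the form is at least $\theta t\sum_a\|f_a\|^2$. Thus the Choi matrix is positive definite.

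For $n$ inputs, let $L_\alpha$, with $\alpha=(i,a)$, denote $L_a$ acting on input $i$. A state $\psi$ has a *moment matrix* $\hat G$ and a *covariance matrix* $G$:

$$\hat G_{\alpha\beta}=\langle L_\alpha^\dagger L_\beta\rangle_\psi,\qquad G_{\alpha\beta}=\hat G_{\alpha\beta}-\overline{\langle L_\alpha\rangle_\psi}\langle L_\beta\rangle_\psi .$$

The function

$$\varphi(x)=\min(x,1)\,\ln\frac{e}{\epsilon\min(x,1)}$$

satisfies the hypotheses of Fact 4.

**Theorem 2 (Entropy bound).** For every $n$ and every pure state $\psi$ on $A^n$, there is an ensemble of pure states $\psi_\omega$ on $A^n$, with covariance matrices $G_\omega$, such that

$$H(\Phi_\epsilon^{\otimes n}(\psi))\ge\epsilon\Big[\mathbb E\operatorname{Tr}\varphi(G_\omega)-(2\Delta+11\theta Kn)\ln\frac e\epsilon\Big].$$

Here $\Delta=\operatorname{Tr}\hat G-\mathbb E\operatorname{Tr}\min(G_\omega,1)$, and $\hat G$ is the moment matrix of $\psi$.

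## IV. Achievability

### A. Channel description

Fix the triangle instance of a machine $\mathsf T$, given by Lemma 1. We first encode it in a real symmetric matrix $N$ indexed by the $2m$ types.

Give each corner $r$ of each triangle an *entry* type and an *exit* type. Their signs are $(+,-)$ if the exponent is $1$, $(-,+)$ if it is $-1$, and $(+,+)$ if it is $0$. Going around the triangle, join the exit type $p$ of each corner to the entry type $q$ of the next. For the three joins, set $N_{pq}=N_{qp}$ equal to $-w$, $1$ and $1$. All other entries of $N$ are zero.

Choose an integer $\ell\ge\max(1,\|N\|)$ and put

$$\kappa=\frac1{512m\ell^4},\qquad\gamma=\frac{\kappa^3}{2m},\qquad M=\frac{\mathbf 1+2\kappa N}{4m}.$$

Then $0\le M\le\frac1{2m}\mathbf 1$ and $M_{pp}=\frac1{4m}$.

Take a port family with parameters $m,k$, and let the input system be one site. Define $K=2mk$ operators

$$L_{q,a}=\sum_p(\sqrt M)_{qp}\,U_{p,a},$$

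where $U_{p,a}$ acts on the port of type $p$. Their norms are at most $\sqrt{2mM_{qq}}\le1$. Our channel is $\Phi=\Phi_\epsilon$ for these operators. Put

$$\eta=10mk^{-1/20}.$$

We assume that $k$ is large enough that $\eta\le1/2$, and note that $\epsilon\le\theta\le\eta$.

For contractions $u=(u_1,\dots,u_m)$ of size $D$, define

$$\Sigma(u)=\bigoplus_{r=1}^m\begin{pmatrix}\mathbf 1&u_r\\u_r^\dagger&\mathbf 1\end{pmatrix},\qquad G(u)=\sqrt M\,\Sigma(u)\sqrt M,$$

with $M$ acting on the type index. Then $0\le G(u)\le\mathbf 1$. Since $N$ has no entries between types with the same $r$, we also have $\operatorname{Tr}G(u)=D/2$.

A pure state of $n$ sites has moment matrix $\hat G=\sqrt M\,\Sigma\sqrt M$. Sum Lemma 3(a) and (b) over the $4m^2$ blocks, and use (c) for the means. This gives

$$\|\hat G-G(u)\|_1\le\eta Kn,\qquad\|G-G(u)\|_1\le\eta Kn\tag{4}$$

for any contractions $u$ of size $nk$ that satisfy Lemma 3(b).

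**Lemma 4.** Let $h=\frac12\ln\frac{2me}\epsilon-\frac{\kappa^2}{4m}\|N\|_2^2$. For unitaries $u$ of size $D$,

$$\Big|\frac1D\operatorname{Tr}\varphi(G(u))-h+\gamma P(u)\Big|\le\frac\gamma{32}.$$

*Proof.* Write $\Sigma(u)=VV^\dagger$, where block column $r$ of $V$ has the two nonzero blocks $V_{(r,+)}=\mathbf 1$ and $V_{(r,-)}=u_r^\dagger$. The nonzero eigenvalues of $G(u)$ are those of

$$V^\dagger MV=\frac{\mathbf 1+\kappa X}{2m},\qquad X=V^\dagger NV,\qquad\|X\|\le2\ell .$$

The block $X_{rr'}$ vanishes unless $rr'$ is an edge, in which case it is a single term $N_{pq}V_p^\dagger V_q$. Hence $\operatorname{Tr}X=0$ and $\operatorname{Tr}X^2=D\|N\|_2^2$.

Each listed triangle gives six closed walks of length three, and there are no others. At each corner, $V_{\rm entry}V_{\rm exit}^\dagger$ is the prescribed power of $u_r$. Therefore $\operatorname{Tr}X^3=-6DP(u)$.

For $|y|\le1/2$,

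$$\big|(1+y)\ln(1+y)-y-y^2/2+y^3/6\big|\le y^4 .$$

Apply this to the $mD$ eigenvalues of $\kappa X$. The main terms give $h-\gamma P(u)$, and the remainder is at most $8\kappa^4\ell^4=\gamma/32$. ∎

### B. Achievability proof

**Lemma 5.** If $\mathsf T$ halts, then

$$H^\infty_{\min}(\Phi)\le\epsilon k\Big(h-\frac{31}{32}\gamma+8m\varphi(\eta)\Big).$$

*Proof.* Take $n\times n$ signed permutation matrices with $P(u)=1$, and use $n$ sites. Whenever $(u_r)_{ij}\ne0$, pair port $(r,+)$ of site $i$ with port $(r,-)$ of site $j$. Each port is paired exactly once. Prepare the two $\mathbb C^d$ factors of each pair in the state $d^{-1/2}\sum_x|x\rangle|x\rangle$. Prepare its two qubits in $Z$-eigenstates with eigenvalues $(u_r)_{ij}$ and $1$, respectively. Call the resulting state $\psi$.

Fix $r$, and put $\Theta_{ab}=\tau(\tilde U_{r,a}^\dagger\tilde U_{r,b})$ and $v_a=\tau(\tilde U_{r,a})$. Then $\Sigma^{(r,+)(r,-)}$ is the sum of $u_r\otimes(\Theta-\bar vv^T)$ and the rank-one matrix of products of means. The latter has trace norm $n\|v\|^2$. By (U2) and (U1), $\|\Theta-\mathbf 1\|_2\le k^{1/20}$ and $\|v\|^2\le k^{1/10}$. It follows that

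$$\|\Sigma^{(r,+)(r,-)}-u_r\otimes\mathbf 1_k\|_1\le n(k^{11/20}+2k^{1/10})\le4nk^{19/20}.$$

So (4) holds with $u'=u\otimes\mathbf 1_k$, and $P(u')=1$.

Regard $|0\rangle$ as the vacuum and $|a\rangle$ as one boson in mode $a$. The output then has $\Xi=\epsilon(\hat G+\theta\mathbf 1)$. Facts 3 and 4 give

$$\begin{aligned}H(\Phi^{\otimes n}(\psi))&\le\operatorname{Tr}g(\epsilon G(u'))+Kn\,g(2\epsilon\eta)\\&\le\epsilon\operatorname{Tr}\varphi(G(u'))+4\epsilon Kn\,\varphi(\eta).\end{aligned}$$

Apply Lemma 4 with $D=nk$ and divide by $n$. ∎

## V. Converse

Subsections A–D prove Theorem 2 for arbitrary operators $L_a$ of norm at most one. Subsection E applies it to our channel.

Fix $n$, a pure state $\psi$ and $t\in(0,\epsilon]$, and let $\rho=\Phi_t^{\otimes n}(\psi)$. The symbol $c_K$ denotes a positive quantity bounded by a fixed power of $K$, whose value may change from line to line. It never depends on $n$, $t$, $c_0$ or the input dimension. It occurs finitely often, and we choose $c_0$ in (2) so that every occurrence is at most $1/\theta$.

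### A. Output operators as polynomials

Call the indices $0a$ *lowering*, the indices $a0$ *raising*, and the indices $ab$ *neutral*. Let $\mu^\dagger$ be $\mu$ with its two entries exchanged. We identify $\alpha=(i,a)$ with the lowering index $0a$ at site $i$.

Every operator $Y$ on $B^n$ equals $p(B)$ for a unique polynomial $p$ in variables $x_{i,\mu}$ that is affine in each block $x_i=(x_{i,\mu})_{\mu\in\mathcal I}$. A multi-index $\boldsymbol\mu$ selects at most one index at each site. Its *support* is the set of sites used, and $|\boldsymbol\mu|$ is the size of the support. We write $\partial_{\boldsymbol\mu}$ for the corresponding derivative.

We need a measurement that estimates all the $A_\mu$. Since $\|A_\mu\|\le2$, the operators

$$\Lambda_z=\frac1{4|\mathcal I|}\Big(\mathbf 1+\frac{\bar\zeta A_\mu+\zeta A_\mu^\dagger}4\Big),\qquad z=(\mu,\zeta)\in\mathcal I\times\{\pm1,\pm i\},$$

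form a POVM. Put $x'_\nu(z)=4|\mathcal I|\zeta\delta_{\mu\nu}$ and $x_\nu(z)=\frac12\big(x'_\nu(z)+\overline{x'_{\nu^\dagger}(z)}\big)$. Then

$$\sum_zx_\nu(z)\Lambda_z=A_\nu,\qquad x_{\nu^\dagger}(z)=\overline{x_\nu(z)},\qquad\|x(z)\|^2\le c_K .$$

Inside expectations, $x=(x_1,\dots,x_n)$ denotes the random point obtained by measuring every site of $\psi$. If $p^\dagger$ is the polynomial of $Y^\dagger$, then at such points

$$\partial_{\boldsymbol\mu^\dagger}p^\dagger(x)=\overline{\partial_{\boldsymbol\mu}p(x)}.\tag{5}$$

Consider tuples $v=(v_\emptyset,(v_\mu)_{\mu\in\mathcal I})$ of vectors in the input space of one site. Let $v_-,v_+,v_\circ$ be the lowering, raising and neutral parts. With $B_\emptyset=\mathbf 1$, define four nonnegative quadratic forms:

$$\begin{aligned}\mathcal A(v)&=\Big\|v_\emptyset+\sum_\mu A_\mu v_\mu\Big\|^2,&\mathcal B(v)&=\sum_{\mu,\nu\in\mathcal I\cup\{\emptyset\}}\langle v_\mu,\Phi_t^\dagger(B_\mu^\dagger B_\nu)v_\nu\rangle,\\ \mathcal M(v)&=\sum_z\Big\|\Lambda_z^{1/2}\Big(v_\emptyset+\sum_\mu x_\mu(z)v_\mu\Big)\Big\|^2,&\mathcal W_w(v)&=\sum_{\mu\in\mathcal I}w_\mu\|v_\mu\|^2 .\end{aligned}$$

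Weights are written as triples $w=(w_-,w_+,w_\circ)$, and a number stands for a constant triple.

For such a form $\mathcal Q$ and a polynomial $p$ with coefficients $p_{\boldsymbol\mu}$, let $\mathcal Q[p]$ be the value of $\mathcal Q^{\otimes n}$ on the tuple $(p_{\boldsymbol\mu}\psi)_{\boldsymbol\mu}$. If $0\le\mathcal Q\le\mathcal Q'$, then $\mathcal Q[p]\le\mathcal Q'[p]$. Write $w^{\boldsymbol\mu}$ for the product of the weights of the entries of $\boldsymbol\mu$. Expanding the tensor powers gives

$$\begin{aligned}\mathcal B[p]&=\langle Y^\dagger Y\rangle_\rho,\\(\mathcal A+\mathcal W_w)[p]&=\sum_{\boldsymbol\mu}w^{\boldsymbol\mu}\|\partial_{\boldsymbol\mu}p(A)\psi\|^2,\\(\mathcal M+\mathcal W_w)[p]&=\sum_{\boldsymbol\mu}w^{\boldsymbol\mu}\,\mathbb E|\partial_{\boldsymbol\mu}p(x)|^2 .\end{aligned}\tag{6}$$

The difference $\mathcal M-\mathcal A$ does not depend on $v_\emptyset$. Evaluating it first where $\mathcal A(v)=0$ and then where $v_\emptyset=0$ shows that

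$$\mathcal A\le\mathcal M\le\mathcal A+\mathcal W_{c_K}.\tag{7}$$

The difference $\Gamma=\mathcal B-\mathcal A$ does not depend on $v_\emptyset$ either. Put

$$s=\sum_aL_av_{0a},\qquad s'=\sum_{\mu\text{ not lowering}}A_\mu v_\mu,\qquad T(v)=\sum_a\Big\|v_{a0}+\sum_bL_bv_{ab}\Big\|^2+\theta\|v_\circ\|^2 .$$

The product $B_\mu^\dagger B_\nu$ vanishes unless $\mu$ and $\nu$ have the same first entry. Grouping by that entry gives

$$\Gamma(v)=\theta\|v_-\|^2+\frac{T(v)}t-\sum_a\langle v_{a0},Fv_{a0}\rangle+\|s\|^2-\|s+s'\|^2 .$$

We have $\|s\|^2\le K\|v_-\|^2$ and $\|s'\|^2\le c_K(\|v_+\|^2+\|v_\circ\|^2)$. Therefore

$$\Gamma(v)\ge\frac\theta2\|v_-\|^2+\frac{T(v)}t-\frac{c_K}\theta\big(\|v_+\|^2+\|v_\circ\|^2\big).\tag{8}$$

Since $T(v)\ge(\theta/c_K)(\|v_+\|^2+\|v_\circ\|^2)$ and $t\le\theta^{78}$, it follows that

$$\mathcal B\ge\mathcal A+\mathcal W_{w'},\qquad w'=4\theta^2(1,t^{-1},t^{-1}).\tag{9}$$

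### B. A bound on all derivatives

In (9) the lowering derivatives have small weight. The next lemma repairs this by using $Y$ and $Y^\dagger$ together.

**Lemma 6.** Let $w=\theta^2(t^{-1/3},t^{-2/3},t^{-1})$. For every $Y=p(B)$,

$$\mathsf N(Y):=\sum_{\boldsymbol\mu}w^{\boldsymbol\mu}\,\mathbb E|\partial_{\boldsymbol\mu}p(x)|^2\le\langle Y^\dagger Y\rangle_\rho^{2/3}\,\langle YY^\dagger\rangle_\rho^{1/3}.$$

*Proof.* Let $w''=\theta^2(t^{-2/3},t^{-1/3},t^{-1})$, so that $\sqrt{w'w''}=2w$ entrywise. By (7), and then by Cauchy–Schwarz in (6),

$$\mathsf N(Y)\le(\mathcal A+\mathcal W_{2w})[p]\le\sqrt{(\mathcal A+\mathcal W_{w'})[p]\;(\mathcal A+\mathcal W_{w''})[p]} .$$

The first factor under the root is at most $\langle Y^\dagger Y\rangle_\rho$, by (9). The second is at most $(\mathcal M+\mathcal W_{w''})[p]$, which equals $\mathsf N(Y^\dagger)$ by (5). Thus $\mathsf N(Y)^2\le\langle Y^\dagger Y\rangle_\rho\,\mathsf N(Y^\dagger)$. The same inequality for $Y^\dagger$ gives

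$$\mathsf N(Y)^4\le\langle Y^\dagger Y\rangle_\rho^2\,\langle YY^\dagger\rangle_\rho\,\mathsf N(Y).$$

As $\mathsf N(Y)$ is finite, the claim follows. ∎

### C. Reduction to linear operators

We now define the ensemble in Theorem 2. Put each site in a set $S$ independently with probability $\delta=\theta^5$. Measure the sites in $S$ with Kraus operators $\Lambda_z^{1/2}$. Let $\omega$ record $S$ and the outcomes, and let $\psi_\omega$ be the resulting state of all $n$ sites. This ensemble does not depend on $t$.

For $\sigma>0$, define

$$q_\alpha(\sigma)=\min_Y\Big\{\langle(B_\alpha-Y)^\dagger(B_\alpha-Y)\rangle_\rho+\sigma t\,\langle YY^\dagger\rangle_\rho\Big\},\tag{10}$$

where $Y$ ranges over all operators on $B^n$.

**Lemma 7.** For $\theta\le\sigma\le1/\theta$,

$$q_\alpha(\sigma)\ge\mathbb E\Big[\frac{\sigma G_\omega}{G_\omega+\sigma}\Big]_{\alpha\alpha}-\theta .$$

*Proof.* Let $Y=p(B)$ be a minimizer, and let $X=B_\alpha-Y$. The choice $Y=0$ shows that $q_\alpha(\sigma)\le2$. Hence

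$$\langle X^\dagger X\rangle_\rho\le2,\qquad\langle Y^\dagger Y\rangle_\rho\le8,\qquad\langle YY^\dagger\rangle_\rho\le\frac2{\theta t}.$$

Lemma 6 gives $\mathsf N(Y)\le\theta^{-3}w_-$, where $w_-=\theta^2t^{-1/3}\ge\theta^{-24}$.

Put $E_{\boldsymbol\mu}=\mathbb E|\partial_{\boldsymbol\mu}p(x)|^2$. Let $\beta$ range over single lowering indices, and let $\mathcal R$ be the set of all other nonempty multi-indices. For $\boldsymbol\mu\in\mathcal R$ we have $w^{\boldsymbol\mu}\ge w_-^{\max(2,|\boldsymbol\mu|)}$, and so $\theta^{-6|\boldsymbol\mu|}\le\theta^{-12}w_-^{-2}w^{\boldsymbol\mu}$. Consequently

$$\sum_\beta E_\beta\le\theta^{-3},\qquad\sum_{\boldsymbol\mu\in\mathcal R}\theta^{-6|\boldsymbol\mu|}E_{\boldsymbol\mu}\le\theta^9 .\tag{11}$$

*1) Measuring the sites in $S$.* For a polynomial $f$, let $f_\omega$ be the operator obtained by substituting the measured values on $S$ and the operators $A_\mu$ elsewhere. Then

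$$\mathbb E\|f_\omega\psi_\omega\|^2=\big((1-\delta)\mathcal A+\delta\mathcal M\big)[f]\le(\mathcal A+\mathcal W_{c_K\delta})[f].$$

Take $f=x_\alpha-p$, the polynomial of $X$, and expand by (6). The term without derivatives is at most $\langle X^\dagger X\rangle_\rho$. By (7) and (11), the other terms sum to at most $c_K\delta\theta^{-3}$. Thus

$$\mathbb E\|(x_\alpha-p)_\omega\psi_\omega\|^2\le\langle X^\dagger X\rangle_\rho+c_K\theta^2 .\tag{12}$$

*2) Replacing $p$ by an affine function.* Generate $x$ and $S$ independently, so that $\omega$ reveals the outcomes on $S$. Put $\tilde x_i=x_i/\delta$ for $i\in S$, and $\tilde x_i=0$ otherwise. Define

$$\lambda_\beta=\partial_\beta p(\tilde x),\qquad l(x')=p(\tilde x)+\sum_\beta\lambda_\beta(x'_\beta-\tilde x_\beta).$$

The coefficients of $l$ depend only on $\omega$. Let $y=\tilde x-x$, and let $j(\boldsymbol\mu)$ count the lowering entries of $\boldsymbol\mu$. Taylor expansion about $x$ gives the exact identity

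$$l(x)-p(x)=\sum_{\boldsymbol\mu\in\mathcal R}\big(1-j(\boldsymbol\mu)\big)\,\partial_{\boldsymbol\mu}p(x)\,y^{\boldsymbol\mu}.$$

Given $x$, the blocks $y_i$ are independent, have mean zero, and satisfy $\mathbb E\|y_i\|^2\le c_K/\delta$. Terms with different supports are therefore orthogonal. Apply Cauchy–Schwarz within each support, and use $|1-j(\boldsymbol\mu)|^2\le4^{|\boldsymbol\mu|}$. This yields

$$\mathbb E|l(x)-p(x)|^2\le\sum_{\boldsymbol\mu\in\mathcal R}(c_K/\delta)^{|\boldsymbol\mu|}E_{\boldsymbol\mu}\le\theta^9 .$$

Given $\omega$, the remaining outcomes are distributed as measurements of $\psi_\omega$. Applying $\mathcal A\le\mathcal M$ on the sites outside $S$ gives $\mathbb E\|(l-p)_\omega\psi_\omega\|^2\le\theta^9$. By the triangle inequality, (12) also holds with $l$ in place of $p$.

Let $\lambda'$ be $\lambda$ with its entries at sites of $S$ set to zero. Let $\mathsf E$ be the event that the site of $\alpha$ is outside $S$, and let $e_\alpha$ be the standard unit vector. On $\mathsf E$, the operator $(x_\alpha-l)_\omega$ is a scalar plus $\sum_\beta(e_\alpha-\lambda')_\beta L_\beta$. Its second moment is at least its variance, so

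$$\mathbb E\big[1_{\mathsf E}\,(e_\alpha-\lambda')^\dagger G_\omega(e_\alpha-\lambda')\big]\le\langle X^\dagger X\rangle_\rho+c_K\theta^2 .\tag{13}$$

*3) Bounding the coefficients.* Expanding $\partial_\beta p(\tilde x)$ about $x$ in the same way gives

$$\mathbb E\|\lambda\|^2\le\sum_\beta E_\beta+\sum_{\boldsymbol\mu\in\mathcal R}|\boldsymbol\mu|(c_K/\delta)^{|\boldsymbol\mu|}E_{\boldsymbol\mu}\le\sum_\beta E_\beta+\theta^9 .$$

Put $v^i_\mu=\partial_{i,\mu}p^\dagger(A)\psi$. By (5), $E_\beta=\mathcal M[\partial_{\beta^\dagger}p^\dagger]$. The two inequalities in (7), together with (5) and (11), give

$$\sum_\beta E_\beta\le\sum_i\|v^i_+\|^2+\theta^9,\qquad\sum_i\|v^i_+\|^2\le\theta^{-3},\qquad\sum_i\|v^i_\circ\|^2\le\theta^9 .$$

Expand $\mathcal B^{\otimes n}=(\mathcal A+\Gamma)^{\otimes n}$ and keep only the terms with exactly one factor $\Gamma$. All discarded terms are nonnegative, so

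$$\langle YY^\dagger\rangle_\rho=\mathcal B[p^\dagger]\ge\sum_i\Gamma(v^i),$$

where the operators in $\Gamma$ act on site $i$. Now use (8) and $T(v)\ge\|v_+\|^2-c_K\|v_+\|\|v_\circ\|$. Summing over $i$ with Cauchy–Schwarz gives

$$t\langle YY^\dagger\rangle_\rho\ge\sum_i\|v^i_+\|^2-c_K\theta^3\ge\mathbb E\|\lambda\|^2-c_K\theta^3 .\tag{14}$$

*4) Conclusion.* For every matrix $G\ge0$,

$$\min_{\lambda'}\big\{(e_\alpha-\lambda')^\dagger G(e_\alpha-\lambda')+\sigma\|\lambda'\|^2\big\}=\Big[\frac{\sigma G}{G+\sigma}\Big]_{\alpha\alpha}.$$

For $G=G_\omega$ this is at most $(G_\omega)_{\alpha\alpha}\le1$, and $\mathsf E$ fails with probability $\delta$. Combine (13) with $\sigma$ times (14). Since $\sigma\le1/\theta$, the total error is at most $c_K\theta^2\le\theta$. ∎

### D. Proof of Theorem 2

Put $b_\alpha=\sqrt t\,B_\alpha$, which is $|0\rangle\langle a|$ at site $i$. By (3), $\rho$ is positive definite. The map $b_a\Phi_t(\cdot)b_a^\dagger$ has Choi form $t\langle f_0,A_{aa}f_0\rangle\le2t\|f_0\|^2$. By (3) again, subtracting it from $\Phi_t$ leaves a completely positive map. Hence

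$$b_\alpha\rho\,b_\alpha^\dagger\le\rho .\tag{15}$$

The dependence of $\rho$ on $t$ is given by

$$t\frac{d\rho}{dt}=-\sum_\alpha\Big(b_\alpha\rho\,b_\alpha^\dagger-\tfrac12\{b_\alpha^\dagger b_\alpha,\rho\}\Big).\tag{16}$$

Indeed, on one site the adjoint of the right side annihilates $\mathbf 1$, multiplies $|0\rangle\langle a|$ and $|a\rangle\langle0|$ by $1/2$, and fixes $|a\rangle\langle b|$. These are the powers of $t$ in Definition 4.

Write $\rho=\sum_j\rho_j|j\rangle\langle j|$ in an eigenbasis. Let $\nu$ be the measure that, for each $\alpha,j,l$, puts mass $|\langle j|B_\alpha|l\rangle|^2\rho_l$ at the point $\xi=\rho_l/(t\rho_j)$. Then

$$\frac{d}{dt}H(\rho)=\int\ln\frac1{t\xi}\,d\nu,\qquad\sum_\alpha q_\alpha(\sigma)=\int\frac\sigma{\xi+\sigma}\,d\nu .\tag{17}$$

The first identity follows from (16). The second follows by minimizing (10) over each matrix entry of $Y$ separately. Moreover,

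$$\int d\nu=\operatorname{Tr}\hat G+\theta Kn,\qquad\int\xi\,d\nu=t^{-2}\sum_\alpha\|\rho^{-1/2}b_\alpha\rho\|_2^2\le t^{-2}Kn,\tag{18}$$

because (15) says that $\|\rho^{-1/2}b_\alpha\rho^{1/2}\|\le1$.

Let $G'=\min(G_\omega,1)$. For every $\sigma>0$,

$$\int\frac\sigma{\xi+\sigma}\,d\nu\ge\mathbb E\operatorname{Tr}\frac{\sigma G'}{G'+\sigma}-2\theta Kn .\tag{19}$$

For $\theta\le\sigma\le1/\theta$ this follows from Lemma 7. For $\sigma<\theta$ the right side is negative. For $\sigma>1/\theta$ the left side is at least its value at $1/\theta$, which is at least $\mathbb E\operatorname{Tr}G'-2\theta Kn$.

Direct integration gives, for $\xi>0$ and $0\le x\le1$,

$$\ln\frac1{t\xi}\ge\int_t^{t^{-3}}\frac{d\sigma}{\xi+\sigma}-2\ln\frac1t-t^3\xi,\qquad\int_t^{t^{-3}}\frac{x\,d\sigma}{x+\sigma}\ge x\ln\frac1{tx}+2x\ln\frac1t-t .$$

Integrate (19) against $d\sigma/\sigma$ over $[t,t^{-3}]$, and use (17) and (18). We obtain

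$$\frac d{dt}H(\rho)\ge\mathbb E\operatorname{Tr}\Big[G'\ln\frac1{tG'}\Big]-(2\Delta+11\theta Kn)\ln\frac1t .$$

Neither $G'$ nor $\Delta$ depends on $t$. As $t\to0$, the output tends to the vacuum and its entropy tends to zero. Integrating over $0<t\le\epsilon$ proves the theorem. ∎

### E. Non-halting machines

**Lemma 8.** If $\mathsf T$ does not halt, the channel of Section IV satisfies

$$H^\infty_{\min}(\Phi)\ge\epsilon k\Big(h-\frac{25}{32}\gamma-32m\varphi(\eta)\Big).$$

*Proof.* By the singular value decomposition, every contraction is the average of two unitaries. The map $u\mapsto G(u)$ is affine and $\operatorname{Tr}\varphi$ is concave. Lemmas 1 and 4 therefore give

$$\operatorname{Tr}\varphi(G(u))\ge nk\Big(h-\frac{25}{32}\gamma\Big)$$

for all contractions $u$ of size $nk$.

Fix $n$ and $\psi$, and apply (4) to each state $\psi_\omega$ in Theorem 2. Fact 4 gives

$$\operatorname{Tr}\varphi(G_\omega)\ge nk\Big(h-\frac{25}{32}\gamma\Big)-Kn\varphi(\eta),\qquad\operatorname{Tr}\min(G_\omega,1)\ge\frac{nk}2-\eta Kn .$$

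Applied to $\psi$ itself, (4) gives $\operatorname{Tr}\hat G\le nk/2+\eta Kn$. Thus $\Delta\le2\eta Kn$.

Since $\theta\le\eta$ and $\eta\ln(e/\epsilon)\le\varphi(\eta)$, the subtracted term in the bracket of Theorem 2 is at most $15Kn\varphi(\eta)$. The lemma follows from $K=2mk$. ∎

## VI. Asymptotic Analysis

*Proof of Theorem 1.* From $\mathsf T$, compute the triangle instance, the matrix $M$ and the number $\gamma$. None of these depends on $k$. By (2), $\ln(1/\epsilon)=78c_0\ln(2mk)$, so

$$\varphi(\eta)=O(k^{-1/20}\ln k)\qquad\text{as }k\to\infty .$$

Enumerate rational port families until one is found with $\eta<1/2$ and $32m\varphi(\eta)<\gamma/32$, testing these strict inequalities in parallel. The search ends by Lemma 2.

Let $\mathcal N_0$ be the covariant extension of the resulting channel $\Phi$, and put

$$R_0=\ln(K+1)-\epsilon k\Big(h-\frac{13}{16}\gamma\Big).$$

By Fact 1 and Lemma 8, $C(\mathcal N_0)\le R_0$ if $\mathsf T$ does not halt. By Fact 1 and Lemma 5, $C(\mathcal N_0)\ge R_0+\epsilon k\gamma/8$ if it halts.

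Choose an integer $j$ with $j\epsilon k\gamma/8\ge J+3$. We have $C(\mathcal N_0^{\otimes j})=jC(\mathcal N_0)$, and the Choi matrix of $\mathcal N_0^{\otimes j}$ can be computed to any precision. Mix in a little of the completely depolarizing channel, and round within the rational affine space of Hermitian, trace-preserving Choi matrices. By Fact 2, this effectively yields a rational channel $\mathcal N$ with $|C(\mathcal N)-jC(\mathcal N_0)|\le1$. Output $\mathcal N$ and a rational number $R\in[jR_0+1,\,jR_0+2]$. ∎

*Proof of Corollary 1.* An algorithm as in part 1 would decide the halting problem, by Theorem 1 with a gap larger than $2J$.

Each number $\chi(\mathcal N^{\otimes n})/n$ is computable, being the maximum of an effectively continuous function over an explicit compact set. If part 2 failed, the largest of these numbers for $n\le f(\mathcal N)$ would always be within $J$ of $C(\mathcal N)$. If part 3 failed, we could compute these lower bounds and the upper bounds $R_j$ until a lower and an upper bound came within $J+1$ of each other. Either conclusion contradicts part 1.

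For part 4, the largest first coordinate of either region is $C(\mathcal N)$, so approximating the region would approximate $C(\mathcal N)$. ∎

## VII. Conclusion

The classical capacity of finite-dimensional memoryless quantum channels cannot be approximated by any algorithm. The same holds for the regions of simultaneous classical–quantum and public–private transmission. Finite-blocklength quantities can still be evaluated, but no computable blocklength guarantees that they are close to capacity.

Our channels have dimensions that grow with the machine, and our gap is additive. The argument does not decide whether $C$ is computable in a fixed dimension, or whether it can be approximated to within a constant factor.

## Appendix A: Construction and Derandomization of the Ports

We prove Lemma 2 using two standard estimates.

- For $s\ge2$, put $\|X\|_{(s)}=(\mathbb E\,\tau|X|^s)^{1/s}$. Matrix martingale differences satisfy $\|\sum_jX_j\|_{(s)}^2\le(s-1)\sum_j\|X_j\|_{(s)}^2$ [28].
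- Let a real function of independent Haar unitaries of size $d$ be $L$-Lipschitz for the $\ell_2$-sum of Hilbert–Schmidt distances. It exceeds its mean by more than $1$ with probability at most $e^{-c_1d/L^2}$, where $c_1>0$ is absolute [29].

The factor $Z$ changes none of the norms in (U1)–(U4), so we omit it. Let $d=k^4$, and choose the $\tilde U_{r,a}$ independently from Haar measure. Take $s=\ln d^2$. Then $\mathbb E\|X\|\le e\|X\|_{(s)}$ for matrices of size at most $d^2$.

Fix a unit coefficient array $c$. The sum in (U1) has $(s)$-norm at most $\sqrt s$. In (U2) and (U3), the terms with $a<b$ form a martingale in $b$. Each increment is a unitary times a sum as in (U1), or its adjoint. Their total therefore has $(s)$-norm at most $s$. The same holds for the terms with $a>b$.

The diagonal operators $U_{p,a}^\dagger\otimes U_{q,a}$ in (U3) are independent for different $a$. Their mean is zero if $q\notin\{p,\bar p\}$, and is $1/d$ times the swap if $q=p$. They contribute at most $2\sqrt s+\sqrt k/d$.

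Thus each norm in (U1)–(U3) has mean $O(\ln k)$. Each is $2\sqrt k$-Lipschitz, so it exceeds its mean by more than $1$ with probability at most $e^{-c_1k^3/4}$. The unit sphere of coefficient arrays has a $1/2$-net of size at most $5^{2k^2}$. A union bound shows that, with probability tending to one, these norms are $O(\ln k)$ uniformly in $c,p,q$.

For (U4), fix $p$ and write $U_a=U_{p,a}$. The matrix in (U4) is Hermitian, and its square has blocks

$$\sum_aU_aU_b^\dagger U_{b'}U_a^\dagger .$$

The diagonal blocks equal $k\mathbf 1$. For $b\ne b'$, the terms with $a\in\{b,b'\}$ have total norm at most $2$. Given $U_b$ and $U_{b'}$, the other terms are independent with mean $\tau(U_b^\dagger U_{b'})\mathbf 1$, and $\mathbb E|\tau(U_b^\dagger U_{b'})|\le1/d$. So the block has expected norm $O(\sqrt{k\ln k})$.

This norm is $4k$-Lipschitz. Hence, with probability tending to one, all off-diagonal blocks have norm $O(\sqrt{k\ln k})$. The square then has norm $O(k^{3/2}\sqrt{\ln k})$, which is less than $k^{8/5}$ for large $k$.

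Port families therefore exist for all large $k$. The conditions (U1)–(U4) are open, and rational unitaries are dense by the Cayley transform, so rational families exist. For a rational candidate, the maximum of each norm over $c$ is computable to any precision. A valid candidate is thus certified in finite time, and testing all candidates in parallel enumerates the rational port families. ∎

## Appendix B: From Games to Triangle Instances

We prove Lemma 1. Put $\|X\|_\tau=\tau(X^\dagger X)^{1/2}$. By an *objective* we mean a rational linear combination of real parts of normalized traces of words in unitary variables and their inverses.

*1) Removing the constraints.* Expand the real part of the value in Fact 5 as an objective $P_0$, and allow the $u_{x,i}$ to be arbitrary unitaries. Define $\zeta\ge0$ by

$$\zeta^2=\sum_{x,i}\|u_{x,i}^2-\mathbf 1\|_\tau^2+\sum_x\sum_{i<j}\|[u_{x,i},u_{x,j}]\|_\tau^2 .$$

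Then $\zeta^2$ is also an objective, and it vanishes on strategies.

We round each question separately to a strategy. Suppose that $v_1,\dots,v_{j-1}$ are commuting Hermitian unitaries, each within $\delta'$ of the corresponding $u_i$. Let $Y$ be the average of $(u_j+u_j^\dagger)/2$ under conjugation by the group they generate. This averaging is a composition of the contractions $X\mapsto(X+v_iXv_i)/2$, so

$$\|Y-u_j\|_\tau\le j(\zeta+\delta').$$

Let $v_j=\operatorname{sgn}Y$, with $\operatorname{sgn}0=1$. It commutes with the earlier $v_i$ and is a nearest unitary to $Y$. Hence $\|v_j-u_j\|_\tau\le2j(\zeta+\delta')$.

By induction, every tuple is within a computable multiple of $\zeta$ of a strategy. If $\mathsf T$ does not halt, it follows that $P_0\le1/2+c\zeta$ for a computable integer $c\ge1$. Then

$$P_1=P_0-2c^2\zeta^2$$

is at most $5/8$ everywhere. If $\mathsf T$ halts, $P_1$ equals $1$ on a signed permutation strategy.

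*2) Substitution.* Suppose a word with coefficient $w$ contains a subword $y$. Replace that occurrence by a fresh variable $v$, and add the term

$$-\lambda\|v-y\|_\tau^2=-2\lambda+2\lambda\operatorname{Re}\tau(v^{-1}y).$$

Setting $v=y$ preserves every value attained on signed permutations. The supremum over unitaries rises by at most $\max_{s\ge0}(|w|s-\lambda s^2)=w^2/(4\lambda)$. At the $j$th substitution, choose an integer $\lambda$ so that this is at most $2^{-j-3}$. The total increase is at most $1/8$, so the supremum stays at most $3/4$ in the non-halting case.

*3) Producing triangles.* First substitute subwords of length two until all words have length at most three. Call the resulting words *main words*, and their variables *old*.

Next substitute twice at each letter of each main word. An occurrence of $u^{\pm1}$ becomes a *second copy* $v'$, tied to $u$ through a *first copy* $v$ by the new words $v^{-1}u^{\pm1}$ and $v'^{-1}v$. Finally, pad every word, including empty words, to length three with fresh dummy variables of exponent zero. Each word now defines a triangle, and these triangles are edge-disjoint.

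It remains to exclude other triangles. A dummy variable lies only in its own triangle. Apart from dummies, a first copy has exactly two neighbours, and they are not adjacent. An old variable is adjacent only to dummies and first copies. Hence a triangle without dummies consists of second copies. These are adjacent only within one main word, so the triangle is a listed one. ∎
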